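# An $O(\lg k)$ Approximation for Minimum Bisection

Claude

*Autonomous unpublished manuscript*

## Abstract

We give an algorithm that approximates minimum bisection by a factor of $O(\lg k)$, where $k$ is the number of edges in an optimal bisection. It runs in expected polynomial time, accepts arbitrary nonnegative capacities, and returns two sides of exactly equal size. The best factor known so far was Räcke's $O(\lg n)$ for graphs with $n$ vertices. Our factor is never asymptotically larger, and it is smaller whenever $k=n^{o(1)}$. For unit capacities it improves exponentially on the best factor we know of that depends only on the optimum. The same guarantee holds for cutting off any prescribed number of vertices.

## 1 INTRODUCTION

Given an undirected graph with edge capacities and an even number, $n$, of vertices, MINIMUM BISECTION asks for a set of exactly $n/2$ vertices whose outgoing edges have the least total capacity. We write $k$ for the number of edges in an optimal solution, taking $k\ge2$ in asymptotic bounds. With unit capacities, $k$ is the optimum itself.

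Bisection is a basic step in circuit layout, in dividing work among processors, and in divide-and-conquer algorithms on graphs. It is most useful when the cut is much smaller than the graph. It is therefore natural to ask whether the approximation factor can be logarithmic in the size of the cut instead of the size of the graph.

We answer this question positively. Theorem 5.3 gives a factor of $O(\lg k)$ in expected polynomial time, with no relaxation of the balance.

The problem is NP-hard [Garey et al., 1976], and so is approximating it by any constant factor [Bonnet, 2026]. The first polylogarithmic factor, $O(\lg^2n)$, is due to [Feige and Krauthgamer, 2002]. The best factor so far, $O(\lg n)$, is due to [Räcke, 2008]. For unit capacities there is an exact algorithm with time $2^{O(k\lg k)}n^{O(1)}$ [Cygan et al., 2021]. Running it when $k\lg k\le\lg n$, and Räcke's algorithm otherwise, gives a factor of $O(k\lg k)$. The closest results to ours are those of [Anand et al., 2024], who build on [Feige and Mahdian, 2006] and obtain factor $O(\lg k)$ for sparsest cut and small-set expansion. Their algorithms do not return a set of prescribed size, so they do not solve bisection.

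Our starting point is the idea by which [Amir, 2001] replaced $\lg n$ with $\lg k$ for treewidth $k$. There, the flow-based separators of [Leighton and Rao, 1999] are applied only to the boundary that a subproblem inherits, and the recursion keeps that boundary small. We too cut every set according to its boundary, and we pay only for logarithms of boundary sizes.

Exact balance adds two difficulties. First, errors accumulate over the levels of the recursion. We guess where the optimal edges split, which leaves $O(\lg k)$ levels. Second, a loss of $\lg k$ per level would still give $\lg^2k$. We make the loss of a level proportional to the entropy with which it scatters the optimal edges, plus a constant. These entropies sum to at most $\lg k$.

Section 2 gives definitions and recalls standard tools. Section 3 partitions a set into parts with well-connected boundaries. Section 4 approximates the graph between such parts by trees. Section 5 presents the approximation algorithm. Until Theorem 5.3, capacities are positive integers bounded by a polynomial in $n$.

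## 2 CUTS AND BISECTIONS

Let $G(V,E)$ have capacities $c(e)$. For disjoint $X,Y\subseteq V$, let $c(X,Y)$ be the capacity between them. For $X\subseteq P$, the *boundary* of $X$ in $P$ is $b_P(X)=c(X,P\setminus X)$. We write $\lg$ for $\log_2$ and $\lg^+t=\max(0,\lg t)$. Our metrics may assign distance zero to distinct points, and $B(v,\rho)$ is the closed ball of radius $\rho$ around $v$.

A *coloring* $\chi$ gives each vertex color 0 or 1. Its *size* is the number of vertices of color 1. An edge is *cut* if its ends have different colors. Let $k_\chi(X)$ be the number of cut edges in $G[X]$, and let $\mathrm{cut}_\chi(X)$ be their total capacity.

**Definition 2.1** *The* entropy *of $\chi$ in $X$ is*
$$H_\chi(X)=\sum_{e\text{ cut in }G[X]}c(e)\lg\frac{\mathrm{cut}_\chi(X)}{c(e)} .$$

By concavity of the logarithm, $0\le H_\chi(X)\le\mathrm{cut}_\chi(X)\lg k_\chi(X)$ when $k_\chi(X)\ge1$. Suppose that $P$ is partitioned into sets $S$. Put $z=\mathrm{cut}_\chi(P)$ and $z_S=\mathrm{cut}_\chi(S)$, and let $F$ be the set of cut edges that join different sets. Then
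$$H_\chi(P)-\sum_SH_\chi(S)=\sum_{S:\,z_S>0}z_S\lg\frac z{z_S}+\sum_{e\in F}c(e)\lg\frac z{c(e)} .\tag{1}$$

**Definition 2.2** *For $X\subseteq P$ and $S\subseteq X$, let $\mu_X(S)=c(S,P\setminus X)$. The* majority color *of $X$ is a color whose class in $X$ has the larger $\mu_X$-weight. The weight of the other class is $\sigma_\chi(X)$. The set $X$ is* linked *in $P$ if $\sigma_\chi(X)\le\gamma\,\mathrm{cut}_\chi(X)$ for every $\chi$, where $\gamma=8000$.*

Single vertices and $P$ itself are linked in $P$.

**Definition 2.3** *Let $Q$ be a capacitated multigraph on a set $I$. A* tree for $Q$ *is a tree $T$ whose leaves are the elements of $I$ (a single node if $|I|=1$). The capacity of a tree edge is the total capacity of the edges of $Q$ whose ends it separates. For $A\subseteq I$, $T(A)$ is the least capacity cut by a coloring of the nodes of $T$ that gives color 1 to $A$ and color 0 to $I\setminus A$.*

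Let $Q(A)$ be the capacity leaving $A$ in $Q$. The tree path of each such edge contains a cut tree edge, so $T(A)\ge Q(A)$. Also $T(A)=T(I\setminus A)$.

We use the usual dynamic program on $T$. Each leaf has a list of options, and each option has a color, a cost, and one or two polynomially bounded integer sizes. For every value of the total sizes, the program minimizes the option costs plus the capacity cut in $T$, in polynomial time. Its state is the color of a node and the total sizes below that node.

**Lemma 2.4 (cf. [Svitkina and Tardos, 2004])** *Sets $A_1,\dots,A_m\subseteq Y$ can be shrunk in polynomial time to disjoint sets with the same union, without increasing any $b_Y(A_i)$.*

PROOF Counting edges gives $b_Y(A\setminus A')+b_Y(A'\setminus A)\le b_Y(A)+b_Y(A')$. So one of any two intersecting sets can give up the intersection without increasing its boundary. Each such step reduces $\sum_i|A_i|$. ∎

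**Theorem 2.5 ([Grötschel et al., 1988])** *Let an infeasible system of linear inequalities, each of known polynomial encoding length, be given by an oracle that returns an inequality violated by any given rational point. In oracle-polynomial time, the ellipsoid method collects from the oracle a subsystem that is already infeasible.*

## 3 USING SEPARATORS OF THE BOUNDARY

Region growing normally loses a logarithm in the sum of the boundaries that it creates. We measure the boundaries in the Euclidean norm instead, and lose only a constant.

### 3.1 REGION GROWING IN THE EUCLIDEAN NORM

Let $d$ be a metric on $X$, and let $\mathrm{vol}(d)=\sum_{e\in E(G[X])}c(e)d(e)$. Give each vertex $v$ the weight $\nu(v)=\sum c(e)d(e)$, summed over its edges in $G[X]$. Put $M=\nu(X)=2\,\mathrm{vol}(d)$. For a radius $\rho>0$ define
$$\rho_j=\frac{\rho}{j+1},\qquad x_j=\frac{2^{1-j}M}{\rho_{j-1}-\rho_j}=j(j+1)2^{1-j}\frac M\rho .$$
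Procedure *carve* (Figure 1) removes heavy balls first while the radius shrinks, as does the Global Carving of [Anand, 2026]. Rule (b) prevents the edges cut in one stage from accumulating on a single later part.

---

PROCEDURE carve($X,d,\rho$)

Set $Y_1\leftarrow X$. For $j=1,2,\dots$ do:

1. For each $v\in X$, choose $A_v=B(v,t)\cap Y_j$ with $t\in[\rho_j,\rho_{j-1}]$ and $b_{Y_j}(A_v)\le x_j$.
2. If $x_j<1$, make all the sets $A_v$ disjoint by Lemma 2.4, output the nonempty ones, and stop.
3. Set $Z_j\leftarrow\emptyset$. Write $K_v$ for the current set $(B(v,\rho_j)\cap Y_j)\setminus Z_j$. While some $v$ satisfies
   (a) $\nu(K_v)>2^{-j}M$, or
   (b) $c(Z_j,K_v)>2x_j$,
   select $A_v$ and add its vertices to $Z_j$.
4. Make the selected sets disjoint by Lemma 2.4 in $Y_j$, and output the nonempty ones. Set $Y_{j+1}\leftarrow Y_j\setminus Z_j$.

---

Figure 1: Partition $X$ into parts of small radius.

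**Lemma 3.1** *Procedure carve runs in polynomial time. It partitions $X$ into parts $S$, each contained in a ball of radius $\rho$, such that*
$$\Big(\sum_Sb_X(S)^2\Big)^{1/2}\le500\,\mathrm{vol}(d)/\rho .$$

PROOF At the start of stage $j$ we have $\nu(B(v,\rho_{j-1})\cap Y_j)\le2^{1-j}M$ for every $v$. This is trivial for $j=1$, and afterwards it follows from rule (a).

An edge $e$ leaves $B(v,t)$ for a set of radii $t$ of measure at most $d(e)$. For $t\le\rho_{j-1}$ it can do so only if it has an end in $B(v,\rho_{j-1})$. Hence the average of $b_{Y_j}(B(v,t)\cap Y_j)$ over $[\rho_j,\rho_{j-1}]$ is at most $x_j$, and step 1 is possible.

The numbers $x_j$ decay exponentially, so step 2 ends the procedure after polynomially many stages. The parts of the last stage cover $Y_j$. They have boundary zero in $Y_j$, because capacities are integers.

Consider any earlier stage. Rule (a) is used at most $2^j$ times, and each use increases $b_{Y_j}(Z_j)$ by at most $x_j$. A use of rule (b) removes more than $2x_j$ from this boundary and adds at most $x_j$. So rule (b) is also used at most $2^j$ times. Thus the stage outputs at most $2^{j+1}$ parts, and it ends with $b_{Y_j}(Z_j)\le2^jx_j$.

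Define a vector $u_j$ indexed by all the parts. Its entry is $b_{Y_j}(S)$ for a part of stage $j$, it is $c(Z_j,S)$ for a later part, and it is zero for an earlier part. Then $b_X(S)=\sum_ju_j(S)$.

Entries of the first kind are at most $x_j$. A later part lies in $B(v,\rho_j)\cap Y_{j+1}$ for some $v$, so its entry is at most $2x_j$ by rule (b). The entries of the later parts sum to at most $2^jx_j$. Therefore
$$\|u_j\|_2^2\le2^{j+1}x_j^2+2x_j\cdot2^jx_j=2^{j+2}x_j^2 .$$
For the last stage $u_j=0$. By the triangle inequality, the norm in the lemma is at most $4(M/\rho)\sum_{j\ge1}j(j+1)2^{-j/2}$. The sum is less than $57$, which proves the bound. ∎

### 3.2 PARTITIONS INTO LINKED SETS

**Lemma 3.2** *Given $X\subseteq P$, we can partition $X$ in polynomial time into sets $S$ that are linked in $P$ and satisfy $\sum_Sb_P(S)^2\le b_P(X)^2$.*

PROOF We show how either to certify that $X$ is linked, or to split it into at least two parts with a smaller sum of squared boundaries. Repeating this on the parts takes fewer than $|X|$ splits.

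Write $\mu=\mu_X$ and $b=\mu(X)=b_P(X)$. If $b=0$, then $X$ is linked. Otherwise use linear programming to look for a metric $d$ on $X$ with
$$\sum_{(u,v)\in X^2}\mu(u)\mu(v)d(u,v)=b^2,\qquad\mathrm{vol}(d)\le b/\gamma .$$
Suppose that a coloring has $\sigma=\sigma_\chi(X)>\gamma\,\mathrm{cut}_\chi(X)$. Multiplying the metric $|\chi(u)-\chi(v)|$ by $b^2/(2\sigma(b-\sigma))\le b/\sigma$ gives a solution. So if there is no solution, $X$ is linked.

Given a solution, we distinguish two cases, as in [Leighton and Rao, 1999]. In both we use $b_P(S)=\mu(S)+b_X(S)$.

First assume that a ball $K$ of radius $1/4$ has $\mu(K)>b/2$. Since $d(u,v)\le d(u,K)+d(v,K)+1/2$, we have $\sum_u\mu(u)d(u,K)\ge b/4$. For $S_t=\{u:d(u,K)>t\}$ this gives
$$\int_0^\infty\mu(S_t)\,dt\ge b/4,\qquad\int_0^\infty b_X(S_t)\,dt\le b/\gamma .$$
So some $S_t$ has $m=\mu(S_t)>0$ and $y=b_X(S_t)\le4m/\gamma\le m/4$. Also $m<b/2$. Splitting $X$ into $S_t$ and its complement gives
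$$(m+y)^2+(b-m+y)^2\le b^2-mb+2by+2y^2<b^2 .$$

Now assume that there is no such ball, and run carve($X,d,1/4$). Every part has $\mu(S)\le b/2$, so $\sum_S\mu(S)^2\le b^2/2$. By Lemma 3.1,
$$\Big(\sum_Sb_P(S)^2\Big)^{1/2}\le\frac b{\sqrt2}+\frac{2000\,b}\gamma<b .$$
In particular, there are at least two parts. ∎

## 4 USING TREES

### 4.1 TREES FOR SETS OF SMALL WEIGHT

The next lemma combines four known ideas. We use the random trees of [Fakcharoenphol et al., 2004], and favor important points as in [Elkin et al., 2018]. We restrict the metrics by the spreading constraints of [Bansal et al., 2014]. We pass from distances to capacities by the duality of [Räcke, 2008].

**Lemma 4.1** *Let $Q$ be a capacitated multigraph on $I$ with integer weights $w_i\ge0$, and let $N\ge1$ be an integer. For an edge $e=uv$, assume that $w(e)=\max(w_u,w_v)$ is positive, and put $\lambda_e=1+\lceil\lg^+(N/w(e))\rceil$. In expected polynomial time we can find polynomially many trees for $Q$ with the following property. For every $A\subseteq I$ with $w(A)\le N$, one of the trees satisfies*
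$$T(A)\le800\sum_{e\text{ leaving }A}c(e)\lambda_e .$$

PROOF Add a point $r$. Call a metric $d$ on $I\cup\{r\}$ *spreading* if all its distances are at most 1 and
$$\sum_{j\in J}w_j\big(d(i,r)-d(i,j)\big)\le N\,d(i,r)\qquad\text{for all }i\in I,\ J\subseteq I .$$
A violated constraint is easy to find, by letting $J$ consist of the positive terms. If $w(A)\le N$, then the 0/1 metric $d_A$ that separates $A$ from all other points, including $r$, is spreading. In a spreading metric,
$$d(i,r)>0\quad\Longrightarrow\quad w\big(I\cap B(i,d(i,r)/2)\big)\le2N .\tag{2}$$

We consider trees for $Q$ with at most $2|I|$ nodes, in which every node is placed at a point of $I\cup\{r\}$ and every leaf is placed at itself. A tree edge is as long as the distance between the places of its ends. Let $d_T$ be the resulting path length, and put
$$F_T(d)=\sum_ec(e)d_T(e),\qquad L(d)=\sum_ec(e)\lambda_ed(e).$$
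Both are linear in $d$, with integer coefficients of polynomial length.

*A tree for one metric.* Let $d$ be spreading. Order $I$ by sampling without replacement with probabilities proportional to $w$, putting the points of weight zero last. For a radius $\rho$, the *center* of $v\in I$ is $r$ if $d(v,r)\le8\rho$. Otherwise it is the first point of $I$ in $B(v,\rho)$.

Choose $\xi$ uniformly in $[0,1)$ and use the radii $2^{t+\xi}$ for integers $t$. Start from a radius at which every center is $r$. End at one at which every point has distance zero from its center. Each $v$ now has a sequence of centers. The prefixes of these sequences form a tree, in which we place each prefix at its last center. Attach $v$ as a leaf below its full sequence.

The edge from a node of radius $\rho$ to its parent has length at most $8\rho+16\rho$. So $d_T(u,v)\le96\rho$, where $\rho$ is the largest radius used at which $u$ and $v$ have different centers. If there is no such radius, $d_T(u,v)=0$. Removing the inner nodes that have only one child leaves at most $2|I|$ nodes and increases no distance between leaves.

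Fix an edge $e=uv$ with $w_u\ge w_v$, and let $\Delta=d(u,v)$. Let $g(\rho)$ be the probability, over the order, that $u$ and $v$ have different centers at radius $\rho$. Averaging over $\xi$ gives
$$\mathbb E\,d_T(e)\le96\Delta+\frac{96}{\ln2}\int_\Delta^\infty g(\rho)\,d\rho .$$
The radii at which exactly one of the two centers is $r$ form an interval of length at most $\Delta/8$.

Suppose that $\rho\ge\Delta$, that neither center is $r$, and that the centers differ. Let $y$ be the first point of $I$ in $B(u,\rho)\cup B(v,\rho)$, and put $m_y=\min(d(u,y),d(v,y))$. The point $y$ lies in only one of the two balls, so $\rho\in[m_y,m_y+\Delta)$. Moreover $d(u,y)\le2\rho<d(u,r)/4$.

List $I\cap B(u,d(u,r)/2)$ as $y_1=u,y_2,\dots$ by nondecreasing $m_y$. If $y=y_s$, then it precedes $y_1,\dots,y_{s-1}$ in the random order. By (2), the contribution of this case to the integral, if the case occurs at all, is at most
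$$\Delta\sum_s\frac{w_{y_s}}{w_{y_1}+\dots+w_{y_s}}\le\Delta\Big(1+\ln\frac{2N}{w_u}\Big)\le2\lambda_e\Delta .$$

Altogether $\mathbb E\,d_T(e)\le400\lambda_e\Delta$. Hence $F_T(d)\le800L(d)$ with probability at least $1/2$, and we repeat until this holds. For a fixed order the tree changes at only polynomially many values of $\xi$, so we may try all the cases instead of sampling a real number.

*Trees for all sets.* Consider the system that requires $d$ to be spreading and requires $F_T(d)\ge800L(d)+1$ for every placed tree $T$. We have shown that it is infeasible, and we have given an oracle for it. Theorem 2.5 yields polynomially many trees whose inequalities exclude all spreading metrics.

In particular, one of them has $F_T(d_A)<800L(d_A)+1$, and so $F_T(d_A)\le800L(d_A)$ by integrality. Coloring each node according to whether its place is in $A$ shows that $T(A)\le F_T(d_A)$. ∎

### 4.2 A HIERARCHY OF LINKED SETS

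Let $\{X_i\}_{i\in I}$ be a partition of $R\subseteq P$. Its *quotient* $Q$ is obtained from $G[R]$ by contracting the parts, dropping loops and keeping parallel edges. Put
$$b_i=b_P(X_i),\qquad w_i=b_i^2,\qquad\mathrm{out}(A)=\sum_{i\in A}c(X_i,P\setminus R).$$
For an edge $e$ between $X_i$ and $X_j$, put $b(e)=\max(b_i,b_j)$. The union of the parts in $A$ has boundary $Q(A)+\mathrm{out}(A)$ in $P$.

Procedure *children* (Figure 2) alternates between merging and splitting, in the manner of [Räcke, 2002, Harrelson et al., 2003]. It uses the trees themselves to find the sets to merge.

---

PROCEDURE children($R,P$), with $R\subseteq P$ and $|R|\ge2$.

1. Partition $R$ into single vertices.
2. Apply Lemma 4.1 to the quotient for every $N=1,2,4,\dots$ up to $2\max(1,w(I))$. Let $\mathcal T$ be the set of all trees found.
3. Look for $T\in\mathcal T$ and $A\subsetneq I$ with $(T(A)+\mathrm{out}(A))^2<w(A)$. If there are none, return the partition and $\mathcal T$.
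4. Replace the parts in $A$ with the partition of their union given by Lemma 3.2. Go to step 2.

---

Figure 2: Partition $R$ into linked sets and find trees for the quotient.

**Lemma 4.2** *Procedure children takes expected polynomial time and returns at least two parts, all linked in $P$. For every $A\subseteq I$ and every $y>0$ with $y\ge Q(A)+\mathrm{out}(A)$, some $T\in\mathcal T$ satisfies*
$$T(A)=O(y+\Lambda),\qquad\text{where }\Lambda=\sum_{e\in E(Q)\text{ leaving }A}c(e)\lg^+\frac y{b(e)} .$$

PROOF Step 3 is done by the dynamic program, which minimizes $T(A)+\mathrm{out}(A)$ for each value of $(|A|,w(A))$. In step 4 the union has boundary at most $T(A)+\mathrm{out}(A)$, so the integer $\sum_ib_i^2$ decreases. It is initially at most $(2c(E))^2$, which bounds the number of iterations. The parts are always linked. There are always at least two, because $A\ne I$.

If $Q(A)=0$, Lemma 4.1 with the largest $N$ gives a tree with $T(A)=0$. Otherwise $A\neq I$ and $w(A)\ge1$. Take $N$ with $w(A)\le N<2w(A)$, take the tree $T$ that Lemma 4.1 provides for $A$, and put $s=T(A)+y$.

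Step 3 found nothing, so $w(A)\le s^2$ and $N\le2s^2$. Thus
$$\lambda_e\le3+2\lg\frac sy+2\lg^+\frac y{b(e)} .$$
Since $Q(A)\le y$, Lemma 4.1 gives
$$\frac sy\le2401+1600\lg\frac sy+1600\frac\Lambda y .$$
For $t\ge1$ we have $1600\lg t\le t/2+O(1)$. Hence $s=O(y+\Lambda)$. ∎

Apply *children* to $P$, then to each resulting part that is not a single vertex, and so on, always measuring boundaries in $P$. This gives a laminar family of fewer than $2|P|$ sets, all linked in $P$. We call it the *hierarchy* of $P$, and we call its members *clusters*. By convention, a one-vertex cluster has itself as its only child, with a one-node tree. The bound of Lemma 4.2 holds trivially for it.

## 5 FACTOR-$O(\lg k)$ APPROXIMATION ALGORITHM

We solve a more general problem, in which giving color $q$ to vertex $v$ costs $a(v,q)\ge0$. For a coloring of $P$, let
$$\mathrm{cost}_a(\chi)=\mathrm{cut}_\chi(P)+\sum_{v\in P}a(v,\chi(v)).$$

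Fix an integer $D\ge2$ and put $\theta=|P|/D$. A pair of clusters $(U,R)$ is a *candidate* if, for some $t\in\{1,\dots,D-1\}$:

- $R$ is a minimal cluster with more than $t\theta$ vertices;
- $U$ is the largest cluster that contains $R$ and has at most $(t+1)\theta$ vertices.

For a fixed $t$ the clusters $R$ are disjoint, so there are at most $D^2$ candidates. The *pieces* of a candidate are $P\setminus U$, $U\setminus R$, and the children $X_i$ of $R$. Empty pieces are omitted.

We make the pieces independent by guessing majority colors, an idea from [Feige and Krauthgamer, 2002]. A *labeling* consists of colors $p_U$, $p_R$ and $q_i$ for $i\in I$. Each end of an edge $uv$ between different pieces gets a *reference color*:

| $u$ lies in | $v$ lies in | reference of $u$ | reference of $v$ |
|---|---|---|---|
| $X_i$ | $X_j$ | $q_i$ | $q_j$ |
| $X_i$ | $P\setminus R$ | $q_i$ | $p_R$ |
| $U\setminus R$ | $P\setminus U$ | $p_U$ | $p_U$ |

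An end whose color differs from its reference pays a *penalty* of $c(uv)$. For a piece $S$, let $a_S$ be the vertex costs $a$ plus these penalties. For $S=X_i$ they depend only on $q_i$. For the other two pieces they depend only on $p_U$ and $p_R$.

Put $A=\{i:q_i\ne p_R\}$. For a tree $T$ of the cluster $R$, the *estimate* of a coloring $\chi$ is
$$\sum_S\mathrm{cost}_{a_S}(\chi|_S)+\mathrm{out}(A)+T(A).\tag{3}$$
The estimate is at least $\mathrm{cost}_a(\chi)$. Indeed, a cut edge between pieces that pays no penalty has two different references. It is then counted in $\mathrm{out}(A)$ or in $Q(A)\le T(A)$.

---

PROCEDURE lgk-cut($P,a,h$)

Returns one coloring of $P$ of each size $0,\dots,|P|$.

1. For each size, record a cheapest coloring that is constant on every component of $G[P]$, using a knapsack program. If none exists, record any coloring of that size. If $h=0$, return these colorings.
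2. Compute the hierarchy of $P$.
3. For each candidate $(U,R)$ do
   (a) For each piece $S$ and each of the at most four possible functions $a_S$, call lgk-cut($S,a_S,h-1$).
   (b) For each $p_U,p_R$, each tree $T$ of $R$ and each total size, minimize (3) over the labels $q_i$ and the colorings returned in (a). Record the resulting coloring of $P$.
4. For each size, return the recorded coloring of least $\mathrm{cost}_a$.

---

Figure 3: A factor-$O(\lg k)$ algorithm for cuts of prescribed size.

Figure 3 displays the algorithm. Step 3(b) is the dynamic program on $T$, followed by a choice of sizes for the two pieces outside $R$.

**Lemma 5.1** *There is an absolute constant $C$ with the following property. For every candidate and every coloring $\chi$ with $z=\mathrm{cut}_\chi(P)>0$, some labeling and tree give $\chi$ an estimate of at most*
$$\mathrm{cost}_a(\chi)+C\Big(z+H_\chi(P)-\sum_SH_\chi(S)\Big).$$

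PROOF Let $p_U,p_R,q_i$ be the majority colors of $U,R,X_i$. Write $z_i=\mathrm{cut}_\chi(X_i)$ and $\sigma_i=\sigma_\chi(X_i)$. All clusters are linked, so $\sigma_i\le\min(\gamma z_i,b_i)$. Likewise, each of $\sum_i\sigma_i$, $\sigma_\chi(U)$ and $\sigma_\chi(R)$ is at most $\gamma z$.

The estimate exceeds $\mathrm{cost}_a(\chi)$ by at most the penalties plus $\mathrm{out}(A)+T(A)$. We bound these three terms.

The penalties of ends inside the sets $X_i$ total $\sum_i\sigma_i$. In the second row of the table, $v$ pays only if $uv$ is cut or $\chi(u)\ne p_R$. These penalties total at most $z+\sigma_\chi(R)$. In the same way, the third row contributes at most $z+2\sigma_\chi(U)$. So the penalties are $O(z)$.

An edge counted in $\mathrm{out}(A)$ has an end $u\in X_i$ with $q_i\ne p_R$. Then $\chi(u)$ differs from $q_i$ or from $p_R$, so $\mathrm{out}(A)\le2\gamma z$.

An edge counted in $Q(A)$ is either cut by $\chi$, or has an end $u\in X_i$ with $\chi(u)\ne q_i$. So $Q(A)\le z+\gamma z\le2\gamma z$, and Lemma 4.2 applies with $y=4\gamma z$. Let $F$ be the set of cut edges between pieces. The same two alternatives, together with $b(e)\ge c(e)$, give
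$$\Lambda\le\sum_{e\in F}c(e)\lg\frac y{c(e)}+\sum_{i:\,\sigma_i>0}\sigma_i\lg^+\frac y{b_i}.$$
If $\sigma_i>0$, then $z_i>0$, and
$$\sigma_i\lg^+\frac y{b_i}\le\sigma_i\lg\frac y{\sigma_i}=\sigma_i\lg\frac{4z}{z_i}+\sigma_i\lg\frac{\gamma z_i}{\sigma_i}\le\gamma z_i\lg\frac{4z}{z_i}+\gamma z_i .$$
The last step uses $\lg t\le t$. By (1), $\Lambda=O\big(z+H_\chi(P)-\sum_SH_\chi(S)\big)$. Lemma 4.2 gives a tree for which $T(A)$ obeys the same bound. ∎

**Lemma 5.2** *Let $\chi$ be a coloring of $P$. Assume that $k_\chi(P)=0$ or that $h\ge\lg k_\chi(P)+\log_D|P|$. Then the coloring of the same size returned by lgk-cut($P,a,h$) costs at most*
$$\mathrm{cost}_a(\chi)+C\big(h\,\mathrm{cut}_\chi(P)+H_\chi(P)\big).$$

PROOF We use induction on $h$. If $k_\chi(P)=0$, step 1 suffices. Otherwise $|P|\ge2$, so $h\ge1$.

Call a set *heavy* if it has more than $\theta$ vertices and induces more than half of the $k_\chi(P)$ cut edges. The set $P$ is heavy. We first find a candidate with no heavy piece.

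Let $U^*$ be a minimal heavy cluster, and choose $t$ with $t\theta<|U^*|\le(t+1)\theta$. Then $1\le t\le D-1$. Let $R\subseteq U^*$ be a minimal cluster with more than $t\theta$ vertices, and let $(U,R)$ be the corresponding candidate. The clusters that contain $R$ form a chain, so $U^*\subseteq U$. Now:

- $P\setminus U$ induces fewer than half of the cut edges.
- $U\setminus R$ has fewer than $\theta$ vertices.
- A child of $R$ is a single vertex or a cluster strictly inside $U^*$, so it is not heavy.

Hence the restriction of $\chi$ to each piece satisfies the assumption of the lemma with $h-1$.

Take the labeling and the tree of Lemma 5.1. For each piece $S$, take the coloring returned for $a_S$ that has the size of $\chi|_S$. By induction, its cost exceeds $\mathrm{cost}_{a_S}(\chi|_S)$ by at most $C\big((h-1)\mathrm{cut}_\chi(S)+H_\chi(S)\big)$. With $z=\mathrm{cut}_\chi(P)$, the union of these colorings has estimate at most
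$$\mathrm{cost}_a(\chi)+C\Big(z+H_\chi(P)-\sum_SH_\chi(S)\Big)+C\Big((h-1)z+\sum_SH_\chi(S)\Big).$$
This equals the claimed bound. Step 3(b) records a coloring of the right size whose estimate is no larger, and its cost is at most its estimate. ∎

**Theorem 5.3** *Given a graph with nonnegative rational capacities and an integer $0\le j\le n$, we can find in expected polynomial time a set $X$ of exactly $j$ vertices such that*
$$c(X,V\setminus X)\le O(\lg(k+2))\cdot c(X^*,V\setminus X^*)$$
*for every set $X^*$ of $j$ vertices, where $k$ is the number of edges leaving $X^*$. Randomness affects only the running time. In particular, MINIMUM BISECTION has a factor-$O(\lg k)$ approximation.*

PROOF Delete the edges of capacity zero. Step 1 of lgk-cut finds a solution of capacity zero if one exists, so assume that $k\ge1$.

First let the capacities be polynomially bounded integers. For each $\ell=1,\dots,\lceil2\lg n\rceil$, run lgk-cut($V,0,2\ell$) with $D=\lceil n^{1/\ell}\rceil$. Keep the best coloring of size $j$.

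For $\ell=\max(1,\lceil\lg k\rceil)$ we have $2\ell\ge\lg k+\log_Dn$. By Lemma 5.2 and the bound after Definition 2.1, this run achieves a factor of at most $1+C(2\ell+\lg k)$. This is at most $C'\lg(k+2)$ for an absolute integer constant $C'$.

For the time bound, the recursive calls made directly by a call on $P$ have at most $4D^2|P|$ vertices in total. Since $D\le2n^{1/\ell}$, the number of calls at any one depth is at most
$$n(4D^2)^{2\ell}\le n\,(16n^{2/\ell})^{2\ell}=2^{8\ell}n^5=n^{O(1)} .$$
The depth is $O(\lg n)$, and each call does an expected polynomial amount of work of its own.

For general capacities, try each edge capacity $c^*$ as the largest capacity leaving $X^*$. Put $\varepsilon=c^*/n^2$ and replace $c(e)$ with
$$c'(e)=\min\big(\lceil c(e)/\varepsilon\rceil,\ 5C'n^5\big).$$
For the correct $c^*$, the new capacity leaving $X^*$ is at most $2c(X^*,V\setminus X^*)/\varepsilon$, and it is also at most $n^4$. The set that we find therefore has new capacity at most $C'\lg(k+2)n^4<5C'n^5$. So it cuts no truncated edge, and its true capacity is at most $\varepsilon$ times its new capacity. Returning the best set over all $c^*$ loses only a further factor of 2. ∎

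## 6 CONCLUSIONS

We showed that minimum bisection, and the minimum cut with any prescribed side size, can be approximated by a factor logarithmic in the number of edges of an optimal solution. Since $k<n^2$, the result contains the $O(\lg n)$ guarantee, although our algorithm uses randomness. For a polylogarithmic number of cut edges the factor is $O(\lg\lg n)$.

For $k=n^{\Omega(1)}$ we obtain no asymptotic gain. The constants and the degree of the polynomial are large, and we have not implemented the algorithm. It remains open whether a factor of $o(\lg k)$ is possible.
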